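\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{Deterministic Iteration of Cylinder Maps and diffusion
at the scale of scattering on resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the slow-fast standard map of the cylinder $\T\times\R$,
\begin{equation}\label{model}
f_\eps:\begin{pmatrix}\theta\\ r\end{pmatrix}\longmapsto
\begin{pmatrix}\theta+\eps^{-1-\alpha}\,(r+\eps v(\theta))\\
r+\eps v(\theta)\end{pmatrix},
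\end{equation}
where $v$ is analytic, has zero average and has nondegenerate critical
points. Only the initial condition is random, and its law is absolutely
continuous. We prove that for every $\alpha\ge1$ the displacement
$r_n-r_0$, $n\sim\eps^{-2}$, converges as $\eps\to0$ to a Brownian motion
with variance $\sigma^2=\int v^2d\theta$. This includes the value
$\alpha=1$, which models repeated scattering on a resonance. A central
limit theorem was previously known for $\alpha>8$.

For the Chirikov standard map with large parameter $K$, this is an
invariance principle for up to $\OO(K^2)$ iterations, where the previous
range was $o(K^{1/4})$. No parameter values are excluded.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation: scattering on resonances}

Consider a Hamiltonian system with one fast angle and with slow variables
moving at speed $\mu\ll1$. Away from resonances, the action $r$ conjugate
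to the angle is an adiabatic invariant. When the slow motion carries the
frequency through zero and there is no capture, $r$ makes a jump of order
$\sqrt\mu$, whose value depends on the phase at the crossing. This is
called {\it scattering on the resonance} (see \cite{AKN,Ne}).

Suppose that the crossings repeat. The phase gained between two of them is
of order $1/\mu$ and depends on $r$, so each jump changes the next phase by
an amount of order $\mu^{-1/2}$. One therefore expects the phases to behave
like independent variables, and {\it the adiabatic invariant to diffuse on
the scale of $1/\mu$ crossings}. With $\eps=\sqrt\mu$, the simplest map
with these features is \eqref{model} with $\alpha=1$. The purpose of this
paper is to prove the expected diffusion for that map.

\subsection{The standard map and elliptic islands}

After rescaling $r$, the map \eqref{model} with $v=\sin2\pi\theta$ is the
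Chirikov standard map with parameter $K=\eps^{-\alpha}$. The diffusive time
is $\eps^{-2}=K^{2/\alpha}$. The predicted variance is the one given by
Chirikov's random phase approximation \cite{Ch} (see \cite{RW} for formal
corrections).

The map is strongly hyperbolic except in {\it critical strips} of width of
order $1/K$, where it folds. The folds create tangencies and elliptic
islands \cite{Du}. On short time scales one can discard the orbits which
come near these strips. For $\alpha=1$ this is impossible, since the
expected number of visits to the strips is of order $K$.

\subsection{Random and deterministic iteration}

Much more is known when the maps themselves are random. Castej\'on, Guardia
and Kaloshin \cite{CGK} study the diffusion limit for random compositions
of nearly integrable cylinder maps, in connection with Arnold diffusion
(see also \cite{GKMR}). Randomly perturbed standard maps are treated in
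\cite{BXY,LS}, and periodic iteration of random surface maps in \cite{DFO}.

On the deterministic side, Blumenthal \cite{Bl} treats compositions of
standard maps with increasing parameters, and Dolgopyat \cite{Do} studies
repeated passages through resonances. The recent preprint \cite{Sl}
concerns positivity of the metric entropy of the standard map. That is a
different question, and we make no use of it.

The closest work is by Blumenthal, De Simoi and Zhang \cite{BDZ}. They
consider \eqref{model} with $v=\sin2\pi\theta$ and point out the relation
between $\alpha=1$ and scattering on resonances. They prove a central limit
theorem for $\alpha>8$, that is, for $o(K^{1/4})$ iterations. To our
knowledge, this is the longest time scale reached so far.

Our proof resembles in outline the martingale approach of \cite{CGK}. There, the martingale problem is
checked on short pieces of orbit, the exceptional zones are shown to be
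visited rarely, and the pieces are assembled on successively larger scales.
In \cite{CGK} the pieces are driven by independent randomness. Here the
independence has to be extracted from a single map, and most of the paper
is devoted to that.

\section{The model and statement of the main result}

Let $\T=\R/\Z$ and $v:\T\to\R$. We use the following assumptions.
\begin{itemize}
\item[{\bf [H0]}] ({\it zero average}) $\int_0^1v\,d\theta=0$.
\item[{\bf [H1]}] ({\it analyticity}) $v$ is real analytic.
\item[{\bf [H2]}] ({\it nondegenerate folds}) $v'$ and $v''$ have no common
zero.
\end{itemize}
Write $(\theta_n,r_n)=f_\eps^n(\theta_0,r_0)$. Sequences are extended to
real times by linear interpolation, and $B_t$ is a standard Brownian
motion.

\begin{thm}\label{main}
Assume {\bf [H0--H2]} and let $\alpha\ge1$. Let $(\theta_0,r_0)$ have any
fixed absolutely continuous law. Then, as $\eps\to0$, the process
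$r_{t/\eps^2}-r_0$ converges weakly in $C[0,T]$, for every $T>0$, to
$\sigma B_t$, where $\sigma^2=\int_0^1v^2d\theta$.
\end{thm}

Put $g(x)=2x+Kv(x)$. A point $z=(x_0,x_1)\in\T^2$ determines a sequence by
\begin{equation}\label{rec}
x_{j+1}+x_{j-1}=g(x_j)\pmod1,\qquad j\in\Z.
\end{equation}
The angles $\theta_j$ satisfy \eqref{rec} with $K=\eps^{-\alpha}$. We
deduce Theorem \ref{main} from the following statement.

\begin{thm}\label{main2}
Assume {\bf [H1--H2]}. Let $\varphi:\T\to\R$ be Lipschitz with zero
average, and put $\sigma^2=\int\varphi^2$ and
$S_n=\sum_{j=0}^{n-1}\varphi(x_j)$. Let $N=N(K)$ satisfy
\[
K^\gamma\le N\le C_0K^2
\]
for some $\gamma,C_0>0$. Let $(x_0,x_1)$ have the law
$\varpi(x_0)\,dx_0dx_1$, where $\varpi$ is a fixed Lipschitz probability
density. Then, as $K\to\infty$, the process $N^{-1/2}S_{tN}$ converges
weakly in $C[0,T]$ to $\sigma B_t$.
\end{thm}

\paragraph{Remarks}
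\begin{itemize}
\item For $v=\sin2\pi\theta$, Theorem \ref{main} gives $\sigma^2=1/2$.
\item The limit is taken along all values of $K$, including those with
accelerator modes \cite{Ch}. We claim weak convergence only, not
convergence of moments.
\item The bound $N=\OO(K^2)$ comes from orbits which stay near the folds
for many consecutive steps. We do not treat $\alpha<1$.
\item The theorems concern the model \eqref{model}. The return map of a
general slow-fast Hamiltonian flow also has a twist and a jump depending on
$r$, and is not treated here.
\end{itemize}

\section{Strategy of the proof}

From now on $\Prob$ is the Lebesgue measure on $\T^2$, and
$z_j=(x_j,x_{j+1})$. Under $\Prob$ the sequence $(x_j)$ is stationary, and
$(x_{-j})$ has the same law. Distances on products are maximum distances.
The parameter $K$ is always large in terms of all fixed quantities. The
constants $C,c>0$ depend only on $v$, $\varphi$ and $C_0$. Further
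dependence is shown by subscripts.

\subsection{Orbits and Jacobi matrices}

Let $a=g'=2+Kv'$ and $a_j=a(x_j)$. Assumptions {\bf [H1--H2]} give:
\begin{itemize}
\item[(M1)] The circle splits into at most $C$ arcs on which $a$ is
monotone. For $\lambda\ge1$, the set $\{|a|\le\lambda\}$ has measure at
most $C\lambda/K$.
\item[(M2)] $|a'|\ge cK$ wherever $|a|\le cK$. In a fixed complex
neighborhood of $\T$ we have $|a|,|a'|,|a''|\le CK$.
\item[(M3)] On the circle,
$|g(x)-g(x')|\le C\max(1,|a(x)|,|a(x')|)\,|x-x'|$.
\end{itemize}
Property (M3) is trivial unless $x$ and $x'$ are close. In that case, on
the arc joining them, either $a$ is monotone or $|a|$ is comparable to $K$.

Intervals of times are intervals of integers. For such an interval $I$, let
$H_I$ be the tridiagonal matrix with diagonal $(a_j)_{j\in I}$ and
off-diagonal entries $-1$. Put $D_{p,q}=\det H_{(p,q)}$, with
$D_{p,p}=0$ and $D_{p,p+1}=1$. Then
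$D_{p,q+1}=a_qD_{p,q}-D_{p,q-1}$, which is the linearization of
\eqref{rec}. Hence, for $p<i\le j<q$,
\begin{gather}
\frac{\partial x_q}{\partial x_{p+1}}\Big|_{x_p}=D_{p,q},\qquad
dx_p\,dx_q=|D_{p,q}|\,d\Prob,\label{area}\\
D_{p,q}D_{i,j}=D_{p,j}D_{i,q}-D_{p,i}D_{j,q},\qquad
H_{(p,q)}^{-1}(i,j)=\frac{D_{p,i}D_{j,q}}{D_{p,q}}.\label{ident}
\end{gather}
We also use two elementary bounds:
\begin{itemize}
\item[(D1)] $|\det H_I|\le\prod_{j\in I}(|a_j|+2)$.
\item[(D2)] If $|a_j|\ge4$ on $I$, then removing an endpoint $j$ from $I$
divides $|\det H_I|$ by at least $|a_j|-1$.
\end{itemize}
This description of orbits and of their hyperbolicity is the one used in
the theory of the anti-integrable limit \cite{AA,AMB}.

\subsection{Times of different types}

Fix a large constant $R$, depending only on $v$. Let $\ell,V,L,W$ be the
integer parts of
\[
(\log K)^{0.6},\qquad(\log K)^{0.7},\qquad(\log K)^{0.8},\qquad
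(\log K)^{0.9}.
\]
Thus $\ell\ll V\ll L\ll W$, $\ \ell^2\gg\log K$ and $C_R^W=K^{o(1)}$. Along
an orbit we distinguish the following times.
\begin{itemize}
\item The time $j$ is {\bf critical} if $|a_j|<R$, and {\bf good} if
$|a_j|\ge K^{3/4}$.
\item The time $j$ is {\bf regular} if the following holds for every
interval $I$ with $j\in I\subset[j-V,j+V]$. The matrix $H_I$ is invertible,
the entries of $H_I^{-1}$ have modulus at most $K^V$, and
$|H_I^{-1}(j,j\pm V)|\le1/8$ whenever $j\pm V\in I$.
\item The time $j$ is a {\bf cut time} if $[j-2L,j+2L]$ has no critical
times, the four times in $[j-1,j+2]$ are good, and each of $[j-L,j]$ and
$[j+1,j+L]$ has at least $L/2$ good times.
\end{itemize}
A critical time can be regular. By a Neumann series, regularity is robust:
\begin{equation}\label{robust}
\parbox{0.84\textwidth}{if $|I|\le2V+1$ and the entries of $H_I^{-1}$ have
modulus at most $K^V$, then changing the diagonal of $H_I$ by at most
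$K^{-3V}$ changes these entries by at most $K^{-V/2}$.}
\end{equation}

The first step of the proof is to show that most orbits remain regular for
$\OO(K^2)$ steps, although they cross the critical strips many times.

\begin{prop}\label{tame}
Fix an integer $m\ge2$. For large $K$ there is a Borel set
$\cT\subset\T^2$ with the following properties. Call $j$ {\bf tame} if
$z_j\in\cT$.
\begin{enumerate}
\item[(a)] The probability that some time in $[0,n]$ is not tame is at most
$C_R(n+W)/(mK^2)$.
\item[(b)] If $\operatorname{dist}(z_j,\cT)\le K^{-5V}$, then $j$ is
regular.
\item[(c)] If $j$ is tame, then $[j-W,j+W]$ contains a cut time.
\end{enumerate}
\end{prop}

The integer $m$ bounds the number of critical times in one passage near the
folds. We let $K\to\infty$ first and $m\to\infty$ afterwards.

\subsection{Cutting orbits and the martingale problem}

At a cut time, the past and the future of a regular orbit are independent
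up to a relative error $K^{-c}$. The martingale problem for the test
function $e^{itr}$ asks for
\begin{equation}\label{mart}
\E\,e^{itS_n/\sqrt N}=e^{-\sigma^2t^2n/(2N)}+o(n/N).
\end{equation}
We check this for short pieces of orbit and then double their length
repeatedly. Each doubling adds $K^{-c}n/N$ to the error, and there are only
$\OO(\log K)$ doublings. So we never need correlations to be as small as
$1/N$. This use of doubling goes back to Ibragimov \cite{Ib}.

\subsection{Plan of the rest of the paper}

Section \ref{sec:crit} analyzes the passages through the critical strips
and proves Proposition \ref{tame}. Section \ref{sec:cut} proves approximate
independence. Section \ref{sec:mart} establishes \eqref{mart} and both
theorems. Appendix \ref{app:measure} contains the measure estimates for
noncritical pieces of orbit, and Appendix \ref{app:aux} two elementary
lemmas.

\section{Passages through the critical strips}\label{sec:crit}

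\subsection{Slopes and local solutions}

The slope $\partial x_1/\partial x_0$ of the curve $\{x_l=\text{const}\}$
is $s_l(z)=D_{1,l}/D_{0,l}$.

\begin{lem}\label{slope}
Consider the set where $|a_j|\ge R/2$ for all $0<j<l$. On this set
$|s_l|\le1$, and $s_l$ is Lipschitz with constant $CK/R^2$, for all $l$.
\end{lem}

\begin{proof}
We have $s_1=0$ and $s_l(z)=1/(a_1-s_{l-1}(z_1))$, so $|s_l|\le2/|a_1|$.
For two points $z,z'$ of the set,
\[
|s_l(z)-s_l(z')|\le\frac{4}{|a_1a_1'|}
\Big(CK|z-z'|+|s_{l-1}(z_1)-s_{l-1}(z_1')|\Big).
\]
By (M3), $|z_1-z_1'|\le C\max(|a_1|,|a_1'|)|z-z'|$. The Lipschitz constants
therefore satisfy $\mathrm{Lip}_l\le CK/R^2+(C/R)\mathrm{Lip}_{l-1}$, and
$R$ is large.
\end{proof}

Let $\rho=C_1R/K$ and $\rho'=c_1R/K$, where $C_1\ge1$ is large and
$c_1\le1$ is small in terms of $v$. We choose $c_1$ so that
$|a(x+u)-a(x)|\le R/2$ for complex $|u|\le\rho'$. Given an orbit, set
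$\rho_j=\rho$ if $j$ is critical, and $\rho_j=\rho'$ otherwise.

\begin{lem}\label{complex}
Suppose that $(p,q)$ has $e$ critical times. For complex data $u_p$, $u_q$,
$(y_j)$ of modulus at most $\rho$, the system
\begin{equation}\label{system}
g(x_j+u_j)-g(x_j)-u_{j-1}-u_{j+1}=y_j,\qquad p<j<q,
\end{equation}
has exactly $2^e$ solutions in the polydisc $\{|u_j|<\rho_j\}$, counted
with multiplicity. Symmetric polynomials in the values of a given
coordinate at these solutions are holomorphic in the data.
\end{lem}

\begin{proof}
Consider $u\mapsto g(x_j+u)-g(x_j)$ on the circle $|u|=\rho_j$. If $j$ is
not critical, the linear term dominates. The modulus is at least
$R\rho'/2$, and there is one zero inside. If $j$ is critical, the quadratic
term dominates by (M2), provided $C_1$ is large. The modulus is at least
$R\rho$, and there are two zeros inside.

In both cases the modulus exceeds $3\rho$, since $R$ is large. The other
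terms of \eqref{system} add up to at most $3\rho$. So they can be switched
off without any solution meeting the boundary of the polydisc, and the
degree is $2^e$. The last claim is the standard property of traces under
finite holomorphic maps \cite[Chapter 5]{GH}.
\end{proof}

When $e=0$ and $y=0$, the solution is unique, holomorphic in $(u_p,u_q)$,
and real for real data. It is an orbit along which each $|a_j|$ changes by
a factor of at most $2$. By (D1) and (D2), $|D_{p,q}|$ changes by a factor
of at most $C^{q-p}$.

\subsection{Three critical times}

Two critical times at a given distance have probability of order $K^{-2}$,
which we cannot neglect. A third one gives a power saving, unless all three
belong to one passage near the folds.

\begin{lem}\label{triple}
Let $1\le k,l_0\le2W$. The probability that $-k,0,l_0$ are successive
critical times and $(0,l_0)$ contains a good time is at most $K^{-2-1/50}$.
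\end{lem}

\begin{proof}
Put $\Lambda=K^{1/20}$. Let $i\in(0,l_0)$ be good, and let $l\le l_0$ be
the first time after $i$ with $|a_l|<\Lambda$. There are $\OO(W^2)$ choices
of $(i,l)$. Fix one, and call $E$ the corresponding event. It is contained
in
\[
E^+=\{|a_{-k}|<R,\quad|a_0|<2R,\quad|a_j|\ge R/2\ \text{ for }-k<j<0\},
\]
and $\Prob(E^+)\le K^{-2+o(1)}$ by Lemma \ref{count}. Put
\[
\Delta=\frac{D_{-k,l}}{D_{-k,0}D_{0,l}}=a_0-s^--s^+,\qquad
s^-=\frac{D_{-k,-1}}{D_{-k,0}},\quad s^+=s_l.
\]
Split $E$ into $E_1=E\cap\{|\Delta|\le1/\Lambda\}$ and
$E_2=E\setminus E_1$. Fix $x_{-k}$, and work on the circle parametrized by
$x_{-k+1}$. Around each point $z^*$ of $E_1$ or $E_2$ we find an arc
contained in $E^+$ in which that set has relative measure at most
$\Lambda^{-1/2}K^{o(1)}$. By Lemma \ref{cover} and Fubini, this gives
$\Prob(E)\le K^{-2-1/40+o(1)}$, which is enough. Stars denote values at
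$z^*$.

\smallskip
{\it The case $z^*\in E_1$.} Lemma \ref{complex} on $(-k,0)$ gives an arc
in $E^+$ parametrized by $x_0$, $|x_0-x_0^*|<\rho'$, with distortion at
most $C^W$. Along it, $|dx_{-1}/dx_0|\le1$ and $|dx_1/dx_0|\le3R$. At any
other point of $E_1$ on this arc, Lemma \ref{slope} and its time reversal
give
\[
|s^\pm-s^{\pm*}|\le (CK/R)\,|x_0-x_0^*|.
\]
By (M2), $|a_0-a_0^*|\ge cK|x_0-x_0^*|$. As $R$ is large, it follows that
$cK|x_0-x_0^*|/2\le|\Delta-\Delta^*|\le2/\Lambda$. So $E_1$ has relative
measure at most $\Lambda^{-1}K^{o(1)}$.

\smallskip
{\it The case $z^*\in E_2$.} Now use $x_l$ as a parameter, in the range
$|x_l-x_l^*|<\Lambda^{3/2}/K$. It is a valid parameter as long as
\begin{equation}\label{boot}
|\Delta-\Delta^*|\le\frac1{2\Lambda},\qquad
|a_j-a_j^*|\le\frac{|a_j^*|}2\quad\text{for }j\in(-k,0)\cup(0,l).
\end{equation}
Under \eqref{boot}, (D2) gives
$|dx_0/dx_l|=|\Delta D_{0,l}|^{-1}\le C\Lambda K^{-3/4}$. We have
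$|dx_j/dx_0|\le1$ for $-k<j<0$, and
\[
dx_j=(D_{0,j}\,dx_l+D_{j,l}\,dx_0)/D_{0,l}\qquad\text{for }0<j<l.
\]
Hence $|dx_j/dx_l|$ is at most $C\Lambda K^{-3/4}$ for $j\le i$, and at
most $C/\Lambda$ for $i<j<l$. So $a_j$ changes by at most $CK^{-5/8}$ in
the first range. It changes by at most $C\Lambda^{1/2}$ in the second,
where $|a_j^*|\ge\Lambda$.

The derivative $\partial s^+/\partial a_j=-(D_{j,l}/D_{0,l})^2$ has modulus
at most $1$, and at most $CK^{-3/2}$ if $j>i$. The derivatives of $s^-$
also have modulus at most $1$. Thus $|\Delta-\Delta^*|\le K^{-1/2}$.

These estimates are strictly better than \eqref{boot}. By continuity the
arc exists over the whole range, lies in $E^+$, and has distortion at most
$C^W$. By (M1), the condition $|a_l|<\Lambda$ holds on a set of relative
measure at most $C^W\Lambda^{-1/2}$.
\end{proof}

\subsection{Tangencies}

The next lemma says that, after a passage with boundedly many critical
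times, the incoming direction is rarely very close to the contracted one.
It plays the role of a Wegner estimate. The exponent does not depend on the
lengths of the noncritical pieces on the two sides.

\begin{lem}\label{wegner}
Let $\Theta=32\cdot4^m$, and let $p\le0<n<q$ with $q-p\le3W$. Let $E$ be
the event that $(p,q)$ has at most $m$ critical times, all in $[1,n]$, and
that
\begin{equation}\label{tangent}
|D_{p,q}|\le K^{-\Theta n}|D_{p,1}D_{n,q}|.
\end{equation}
Then $\Prob(E)\le K^{-10}$.
\end{lem}

\begin{proof}
Fix $x_p$ and a point $z^*\in E$ with this value of $x_p$. Apply Lemma
\ref{complex} on $(p,1)$. We get a holomorphic family of orbits $x_j(t)$,
$|t|\le\rho$, with $x_p(t)=x_p^*$ and $x_1(t)=x_1^*+t$. Apply it also on
$(n,q)$. We get a holomorphic graph $x_{n+1}=h(x_n)$,
$|x_n-x_n^*|\le\rho$, along which $x_q=x_q^*$. (If one of these intervals
is empty, the corresponding graph is constant.)

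By the Schwarz lemma, $|x_0(t)-x_0^*|\le|t|$ and
$|h(x)-x^*_{n+1}|\le|x-x_n^*|$. For $|t|\le\tau_0=K^{-3n}$ and
$1\le j\le n+1$, we get $|x_j(t)-x_j^*|\le(CK)^n|t|\le K^{-3/2}$. On this
disc define
\[
f(t)=x_{n+1}(t)-h(x_n(t)).
\]
Then $f(0)=0$ and $|f|\le2K^{-3/2}$.

\smallskip
{\it Step 1: $f$ is not flat.} Consider \eqref{system} on $(p,q)$ at $z^*$,
with $u_p=u_q=0$, $y_n=y$ and all other $y_j=0$. It has $d\le2^m$ solutions
$u^{(i)}(y)$. The polynomial $Q(t,y)=\prod_i(t-u_1^{(i)}(y))$ is monic of
degree $d$ in $t$. It is holomorphic and bounded by $1$ for
$|t|,|y|\le\rho$.

Follow $x_j(t)$ up to time $n$, and continue with the orbit of
$(x_n(t),h(x_n(t)))$. This gives a solution with $y=f(t)$ and $u_1=t$. So
$Q(t,f(t))=0$, and the Schwarz lemma gives $|Q(t,0)|\le2K|f(t)|$. Put
\[
\tau=K^{-20\cdot2^mn},\qquad M=\max_{|t|\le\tau}|f'(t)|.
\]
Since $\max_{|t|=\tau}|Q(t,0)|\ge\tau^d$ and $|f|\le\tau M$ on this disc,
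we obtain
\[
M\ge\tau^{d-1}/(2K)\ge\tau^d.
\]
Let $P$ be the Taylor polynomial of $f'$ of degree $d-1$, and put
$\delta=K^{-12\cdot2^m}$. By the Cauchy estimates, for $|t|\le\tau$,
\[
|f'-P|\le C_m\tau^d\tau_0^{-d-1}\le C_mK\tau\tau_0^{-d-1}M\le\delta M.
\]

\smallskip
{\it Step 2: $f'$ is small on $E$.} Let $t\in(-\tau,\tau)$ be such that the
orbit $x_j(t)$ belongs to $E$. By \eqref{area} and \eqref{ident},
\[
\frac{D_{p,q}}{D_{p,1}D_{n,q}}=x_{n+1}'(t)-s_{q-n}(z_n(t))\,x_n'(t).
\]
The derivative $f'(t)$ is given by the same formula, with $s_{q-n}$
evaluated at $(x_n(t),h(x_n(t)))$. The two points are at distance at most
$|f(t)|\le\tau M$, and Lemma \ref{slope} applies to both. Since
$|x_n'(t)|\le(CK)^n$, \eqref{tangent} gives
\[
|f'(t)|\le K^{-\Theta n}+K^{3n}\tau M\le2\delta M.
\]

Thus $|P(t)|\le3\delta M$ at such $t$, while
$\max_{|t|\le\tau}|P|\ge M/2$. By Lemma \ref{poly}, these $t$ have relative
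measure at most $C_mK^{-12}$ in $(-\tau,\tau)$. Passing to the coordinate
$x_{p+1}$ costs a factor $C^W$. Lemma \ref{cover} and Fubini finish the
proof.
\end{proof}

\subsection{Proof of Proposition \ref{tame}}

Let $\cT$ be the set of points whose orbit has the following properties on
the interval $[-W,W]$.
\begin{itemize}
\item[(T1)] Every subinterval of $\ell$ noncritical times has at most
$\ell/10$ times which are not good.
\item[(T2)] Either there are at most two critical times, or there are at
most $m$ and no good time lies between two of them.
\item[(T3)] No translate of an event from Lemma \ref{wegner} occurs with
$(p,q)\subset[-W,W]$.
\end{itemize}

{\it Proof of (a).} By Lemmas \ref{mostgood} and \ref{wegner}, (T1) or (T3)
fails around some time in $[0,n]$ with probability $o((n+W)K^{-2})$.

Suppose that a window has at least three critical times and a good time
between two of them. Then a translate of the event of Lemma \ref{triple},
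or of its time reversal, occurs. The total probability of this is also
$o((n+W)K^{-2})$.

In the remaining case, (T2) fails because of more than $m$ critical times
with no good time between them. Then at least $m$ times $j\in[-W,n+W]$
satisfy $z_j\in\mathcal P$, where $\mathcal P$ is the set of Lemma
\ref{pairs}. By Markov's inequality, this has probability at most
$C_R(n+W)/(mK^2)$.

\smallskip
{\it Proof of (b).} Let $z\in\cT$ and $(p,q)\subset[-V,V]$. We claim that
\begin{equation}\label{detlow}
|D_{p,q}|\ge K^{-V/10}\prod_{p<j<q}(|a_j|+2).
\end{equation}
By (D2), on noncritical intervals the determinant is at least $K^{-o(1)}$
times the corresponding product.

Suppose that the critical times of $(p,q)$ lie in a subinterval with at
most $(m+1)\ell$ elements. Then (T3) gives \eqref{detlow}, with the better
factor $K^{-C_m\ell}$.

Otherwise, by (T1) and (T2), there are exactly two critical times $i<j$,
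with $j-i>\ell$. By (T1), $|D_{i,j}|\ge K^{\ell/2}$. By (T3), applied to
$(p,j)$ and $(i,q)$, and by \eqref{ident},
\[
\left|\frac{D_{p,q}}{D_{p,i}D_{i,j}D_{j,q}}\right|
=\left|\frac{D_{p,j}}{D_{p,i}D_{i,j}}\cdot\frac{D_{i,q}}{D_{i,j}D_{j,q}}
-\frac1{D_{i,j}^2}\right|\ge K^{-2\Theta}-K^{-\ell}.
\]
This proves \eqref{detlow} in all cases.

Now \eqref{ident} and (D1) give
\[
|H_{(p,q)}^{-1}(i,j)|\le K^{V/10}\prod_{i\le k\le j}(|a_k|+2)^{-1}.
\]
By (T1) and (T2), each of $[-V,0]$ and $[0,V]$ has at least $V/2$ good
times. So the entries with indices $(0,\pm V)$ are at most $K^{-V/4}$.
Moving $z$ by $K^{-5V}$ changes each $a_j$, $|j|\le V$, by at most
$K^{-3V}$. Hence (b) follows from \eqref{robust}.

\smallskip
{\it Proof of (c).} By (T2), $[-W,W]$ contains $5L$ consecutive noncritical
times. By (T1), there are four consecutive good times within distance
$\ell$ of the middle of this stretch. By (T1) again, the second of them is
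a cut time. \qed

\section{Approximate independence}\label{sec:cut}

\subsection{Cutting an orbit}

Put $\Xi=\{\xi\in\R:|\xi|\le1/2-K^{-1/2}\}$ and
\[
\delta_j=\begin{cases}4K^{-3/4}&\text{if }j=0,1,\\
16K^{-3/2}&\text{for the other }|j|\le L,\\
K^{-L/3}&\text{if }|j|>L.\end{cases}
\]

\begin{lem}\label{cut}
Let $1\le k\le K^4$ and $2\le k'\le K^4$. Let $\Omega$ be the set of $z$
for which $0$ is a cut time and all times in $(-k,k')$ are regular. There
is an injective map
\[
\Psi:\Omega\times\Xi^2\to\T^2\times\T^2,\qquad
(z,\xi^-,\xi^+)\mapsto(z^-,z^+),
\]
which is locally the restriction of an analytic map with Jacobian of
modulus $1+\OO(K^{-1/3})$. Moreover, $x^+_{k'}=x_{k'}$ and
\[
|x_j^--x_j|\le\delta_j\quad(-k\le j\le0),\qquad
|x_j^+-x_j|\le\delta_j\quad(1\le j\le k').
\]
\end{lem}

\begin{proof}
{\it Step 1: the linear problem.} Fix $z\in\Omega$. Call a diagonal $(b_j)$
{\it allowed} if $|b_j-a_j|\le\delta_j\max|a'|$. Let $H$ be the Jacobi
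matrix with an allowed diagonal on an interval $I\subset(-k,k')$. We claim
that $H$ is invertible and
\begin{equation}\label{green}
\max_i|H^{-1}(i,j)|\le\begin{cases}4/|a_j|&\text{if }|j|\le L,\\
4K^V&\text{for all }j.\end{cases}
\end{equation}
We use a paving argument of the kind found in \cite{FS}. Let $Hu=y$, and
let $U=\max|u_j|$ be attained at $i$.

If $|i|\le2L$, then $|b_i|\ge\frac34|a_i|$. The $i$-th equation gives
$|b_i|U\le|y_i|+2U$, so $U\le4|y_i|/|a_i|$.

If $|i|>2L$, solve the equations on $I\cap[i-V,i+V]$. There
$|b_j-a_j|\le K^{-3V}$. By regularity of $i$ and \eqref{robust}, the two
boundary terms contribute at most $U/2$. So
$U\le4K^V\sum_{|j-i|\le V}|y_j|$.

Taking $y=0$ gives invertibility. Taking $y$ equal to a coordinate vector
$e_j$ gives \eqref{green}, since for $|j|\le L$ the second case cannot
occur.

\smallskip
{\it Step 2: construction.} We look for an orbit $x_j^-=x_j+u_j$,
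$-k\le j\le1$, with $u_{-k}=0$ and $u_1=\xi^-$. We require
\[
g(x_j+u_j)-g(x_j)=u_{j-1}+u_{j+1},\qquad-k<j\le0.
\]
This reads $H(u)u=\xi^-e_0$, where $H(u)$ has the diagonal
$\int_0^1a(x_j+tu_j)\,dt$. The diagonal is allowed when $u$ lies in the box
$\{|u_j|\le\delta_j\}$.

For such $u$, let $w=H(u)^{-1}\xi^-e_0$ and $w_1=\xi^-$. Applying
\eqref{green} on $(-k,j]$ gives
\[
\max_{i\le j}|w_i|\le4|w_{j+1}|/|a_j|\qquad\text{for }-L\le j\le0.
\]
Since $0$ is a cut time, it follows that $|w_j|\le\delta_j/2$ for all
$j\le0$. Brouwer's theorem gives a solution with $|u_j|\le\delta_j/2$. It
is unique in the box, because the difference of two solutions lies in the
kernel of a matrix with allowed diagonal. It is locally analytic in
$(z,\xi^-)$ by the implicit function theorem.

In the same way we construct $x_j^+$, $0\le j\le k'$, with
$x_0^+=x_0+\xi^+$ and $x_{k'}^+=x_{k'}$. This defines $\Psi$.

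\smallskip
{\it Step 3: injectivity.} Suppose that $(z,\xi^-,\xi^+)$ and
$(\tilde z,\tilde\xi^-,\tilde\xi^+)$ have the same image. Then
$\tilde x_j=x_j+w_j$, where $|w_j|\le\delta_j$ and $w_{-k}=w_{k'}=0$. The
numbers
\[
g(x_j+w_j)-g(x_j)-w_{j-1}-w_{j+1},\qquad-k<j<k',
\]
are integers. Subtracting the equations of Step 2 shows that they vanish
for $j\ne0,1$. For $j=0$ and $j=1$ they equal $\xi^--\tilde\xi^--w_1$ and
$\xi^+-\tilde\xi^+-w_0$. These have modulus less than $1$, so they vanish
too. By Step 1, $w=0$, and then $\xi^\pm=\tilde\xi^\pm$.

\smallskip
{\it Step 4: the Jacobian.} The map
$(x_{-k},x_{k'},\xi^-,\xi^+)\mapsto(x^-_{-k},x^+_{k'},x_1^-,x_0^+)$ is
unipotent. By \eqref{area}, the Jacobian of $\Psi$ is, up to sign,
\[
\frac{D_{-k,k'}(z)}{D_{-k,1}(z^-)\,D_{0,k'}(z^+)}.
\]
By \eqref{ident} and \eqref{green}, the numerator equals
$D_{-k,1}(z)D_{0,k'}(z)(1+\OO(K^{-3/2}))$. Interpolate linearly between the
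diagonals, and use $\partial\log|\det H|/\partial b_j=H^{-1}(j,j)$. By
\eqref{green}, replacing $z$ by $z^\pm$ changes the logarithms of the two
factors by at most
\[
CK^{1/4}K^{-3/4}+CLK^{-1/2}+CK^4K^{1-L/3}K^V=\OO(K^{-1/3}).\qedhere
\]
\end{proof}

\begin{cor}\label{short}
For $1\le j\le K^{1/30}$ we have $|\E\,\varphi(x_0)\varphi(x_j)|\le
K^{-1/5}$.
\end{cor}

\begin{proof}
Take $k=1$ and $k'=j+1$. The set $\Omega$ contains all orbits for which
every time in $[-2L,j+2L]$ is good. So the domain and the image of $\Psi$
both have measure $1-\OO((j+L)K^{-1/4})$. Changing variables by $\Psi$
gives
\[
\E\,\varphi(x_0)\varphi(x_j)=\Big(\int\varphi\Big)^2
+\OO\big((j+L)K^{-1/4}\big).\qedhere
\]
\end{proof}

\subsection{A mixing inequality}

An {\it observable on $[p,q]$} is a function of $(z_p,\dots,z_q)$ with
values in $[0,1]$ and Lipschitz constant at most $K^{10V}$. We always
require $q-p\le K^3$.

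Let $A^-$ and $A^+$ be observables on $[p,q]$ and $[p',q']$, and let
$q+W\le\tau\le p'-W$. Let $\Omega_\tau$ be the event that $\tau$ is a cut
time and all times in $(p,q')$ are regular. Suppose $q'-p\le K^4$. The map
of Lemma \ref{cut}, centered at $\tau$, moves the arguments of $A^\pm$ by
at most $K^{-L/3}$. For the coordinate $x_{q'+1}$ this follows from
\eqref{rec}. Since $L\gg V$, changing variables gives
\begin{equation}\label{cutineq}
\E(A^-A^+\one_{\Omega_\tau})\le(1+CK^{-1/3})\,\E A^-\,\E A^++K^{-150}.
\end{equation}

A {\it past function at $q$} is a function $A^-\le1$ which is a sum of at
most $K^4$ terms of the following kind. Each term is an observable on some
interval $[p,q]$, and vanishes unless all times in $(p,q]$ are regular. A
{\it future function at $p'$} is defined in the same way, with intervals
$[p',q']$ and regularity on $[p',q')$. Put $\Gamma=10W$ and
$\eta=K^{-1/5}$.

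\begin{prop}\label{mixing}
Let $A^-$ be a past function at $q$, and let $A^+$ be a future function at
$q+\Gamma$. Let $G$ be the event that all times in $[q,q+\Gamma]$ are tame.
Then
\[
\E(A^-A^+\one_G)\le\E A^-\,(\E A^++\eta)+K^{-100}.
\]
\end{prop}

\begin{proof}
Let $\tau_0=q+7W$. On the part of $G$ where $\tau_0$ is a cut time, apply
\eqref{cutineq} to each pair of terms. This part contributes at most
\[
(1+CK^{-1/3})\,\E A^-\,\E A^++K^{-140}.
\]

Let $A^0$ be an observable on $[\tau_0-W,\tau_0+W]$ which equals $1$ if
some time in this interval is not good, and vanishes if $|a_j|\ge2K^{3/4}$
throughout it. By (M1), $\E A^0\le CWK^{-1/4}$. On the rest of $G$ we have
$A^+\le1=A^0$. By Proposition \ref{tame}(c), there is a cut time
$\tau\in[q+W,q+3W]$. Apply \eqref{cutineq} to the terms of $A^-$ and to
$A^0$, and sum over $\tau$. The contribution is at most
$CW^2K^{-1/4}\,\E A^-+K^{-140}$.
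\end{proof}

We now discard the irregular orbits in a way compatible with this
inequality. Put
\[
\chi_j=\max\big(0,\,1-K^{5V}\operatorname{dist}(z_j,\cT)\big).
\]
Let $(U_j)$ be independent uniform variables on $(0,1)$, independent of
$z$. Call $j$ {\it lost} if $U_j>\chi_j$. A tame time is never lost, and
$\chi_j>0$ implies that $j$ is regular.

\begin{cor}\label{cov}
Let $I=[p,q]$ and $I'=[q+\Gamma,q']$ have length at most $K^3$. Let
\[
X=\Phi\,\one_{\{\text{no time in $I$ is lost}\}},
\]
where $\Phi$ is a complex function of $(x_j)_{j\in I}$ with $|\Phi|\le1$
and Lipschitz constant at most $K^4$. Let $X'$ be of the same form on $I'$.
Then
\[
|\E XX'-\E X\,\E X'|\le C\sqrt\eta\,\big(|1-\E X|+|1-\E X'|\big)
+C_R\Gamma K^{-2}.
\]
\end{cor}

\begin{proof}
Let $\zeta,\zeta':\mathbb C\to[0,1]$ have Lipschitz constant at most
$K^{10}$. Decompose according to the last lost time. The average of
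$\zeta(X)$ over the variables $U_j$ is
\[
\zeta(\Phi)\prod_{i\in I}\chi_i
+\zeta(0)\sum_{j\in I}(1-\chi_j)\prod_{j<i\le q}\chi_i,
\]
which is a past function at $q$. In the same way, the averages of
$\zeta'(X')$ and $1-\zeta'(X')$ are future functions at $q+\Gamma$. Apply
Proposition \ref{mixing} to both. By Proposition \ref{tame}(a),
\begin{equation}\label{phi}
|\mathrm{Cov}(\zeta(X),\zeta'(X'))|\le
\min\big(\eta\,\E\zeta(X),\ \E\zeta'(X')\big)+C_R\Gamma K^{-2}.
\end{equation}
Here the second entry of the minimum is the trivial bound.

Let $Y$ be the positive or negative part of $\mathrm{Re}(1-X)$ or of
$\mathrm{Im}(1-X)$. Define $Y'$ likewise from $X'$. With $h=K^{-10}$, write
\[
Y=h\sum_{0\le i<2/h}\min\big(1,(Y/h-i)_+\big),
\]
and the same for $Y'$. Applying \eqref{phi} to each pair of terms gives
\[
|\mathrm{Cov}(Y,Y')|\le\int_0^2\!\!\int_0^2
\min\big(\eta\,\Prob(Y>y),\,\Prob(Y'>y')\big)\,dy\,dy'+C_R\Gamma K^{-2}.
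\]
Use the first entry of the minimum where $y'\le y/\sqrt\eta$, and the
second elsewhere. The integral is then at most
$\frac12\sqrt\eta\,(\E Y^2+\E Y'^2)$. Finally, $|X|\le1$ implies
\begin{equation}\label{ltwo}
\E|1-X|^2\le2\,\mathrm{Re}(1-\E X),
\end{equation}
and similarly for $X'$.
\end{proof}

\section{The martingale problem}\label{sec:mart}

\subsection{Short pieces and doubling}

Fix $t\in\R$ and $T>0$. Put $\lambda=t/\sqrt N$,
$\kappa=\sigma^2\lambda^2/2$ and $n_0=\lceil N^{1/100}\rceil$. Define
\[
\psi_n=\E\big(e^{i\lambda S_n}\one_{\{\text{no time in $[0,n)$ is
lost}\}}\big).
\]

\begin{lem}\label{doubling}
For every large fixed $m$, uniformly in $n_0\le n\le TN$,
\[
|\psi_n-e^{-\kappa n}|\le\frac nN\Big(\frac{C_R}m+o(1)\Big)
\qquad\text{as }K\to\infty.
\]
\end{lem}

\begin{proof}
Let $e_n=(N/n)|\psi_n-e^{-\kappa n}|$. Recall that $K^{-2}\le C_0/N$ and
$n_0\ge K^{\gamma/100}$.

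First let $n_0\le n\le3n_0$. By Corollary \ref{short},
$\E S_n^2=n\sigma^2+\OO(n^2K^{-1/5})$. Also $\E S_n=0$ and $|S_n|\le Cn$.
Taylor's formula and Proposition \ref{tame}(a) give
\[
e_n\le\frac{C_R}m+C_t\big(nK^{-1/5}+n^2N^{-1/2}\big)=\frac{C_R}m+o(1).
\]

Now let $n>3n_0$. Write $n=n_1+(\Gamma-1)+n_2$ with $|n_1-n_2|\le1$, so
that $n_0\le n_1,n_2\le n/2$. Assume that $e_{n_1},e_{n_2}\le1$. We have
$\psi_n=\E(XZX')$, where the three factors correspond to the three
subintervals. By stationarity, $\E X=\psi_{n_1}$ and $\E X'=\psi_{n_2}$.
Hence $|1-\E X|$ and $|1-\E X'|$ are at most $C_tn/N$.

Since $\varphi$ has zero average, Proposition \ref{tame}(a) gives
$|1-\E Z|\le C_{R,t}\Gamma^2/N$. Write
\[
XZX'=XX'+(Z-1)+(XX'-1)(Z-1).
\]
Apply Corollary \ref{cov} to the first term. Apply the Cauchy--Schwarz
inequality and \eqref{ltwo} to the third. We obtain
\[
|\psi_n-\psi_{n_1}\psi_{n_2}|\le
\frac{C_{R,t}}N\big(\sqrt\eta\,n+\Gamma^2+\Gamma\sqrt n\big).
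\]
Since $|\psi_{n_i}|\le1$ and $\kappa\Gamma\le C_t\Gamma/N$, it follows that
\[
e_n\le\max(e_{n_1},e_{n_2})+K^{-c_\gamma}
\]
for some $c_\gamma>0$. After $\OO(\log K)$ halvings we reach the range
$[n_0,3n_0]$. The accumulated error is $o(1)$. For large $m$, the
assumption $e_{n_i}\le1$ is therefore maintained throughout the induction.
\end{proof}

\subsection{The global limit: proof of Theorem \ref{main2}}

{\it One-dimensional distributions.} By Proposition \ref{tame}(a), the
probability that some time in $[0,TN]$ is lost is $\OO(1/m)$. Let
$K\to\infty$ and then $m\to\infty$ in Lemma \ref{doubling}. We find that,
under $\Prob$,
\begin{equation}\label{clt}
N^{-1/2}S_n\Rightarrow\mathcal N(0,\sigma^2u)\qquad
\text{whenever }n/N\to u\in[0,T].
\end{equation}
For $n<n_0$ this is trivial.

\smallskip
{\it Finite-dimensional distributions.} Consider the joint characteristic
function of finitely many increments, with the weight $\varpi(x_0)$.
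Deleting the first $\Gamma$ terms of each increment changes it by $o(1)$.
Apply Corollary \ref{cov} at each of the resulting gaps. Discarding the
orbits with lost times costs $\OO(1/m)$ each time. So the expectation
equals the product of $\E\varpi(x_0)=1$ and the characteristic functions of
the increments, up to $\OO(1/m)+o(1)$. By \eqref{clt}, the
finite-dimensional distributions converge to those of $\sigma B_t$.

\smallskip
{\it Tightness.} Since $\varpi$ is bounded, it suffices to work under
$\Prob$. We follow the proof of Ottaviani's inequality. Fix $b>0$ and a
small $u>0$, and let $n=\lceil uN\rceil$.

Let $\zeta$ and $\zeta'$ be piecewise linear functions with values in
$[0,1]$. We take $\zeta(x)=0$ for $|x|\le4b$ and $\zeta(x)=1$ for
$|x|\ge5b$. We take $\zeta'(x)=0$ for $|x|\le b/2$ and $\zeta'(x)=1$ for
$|x|\ge b$. With $\bar S_j=S_j/\sqrt N$ and $1\le j\le n$, put
\[
A_j^-=\zeta(\bar S_j)\prod_{0\le i<j}\big(1-\zeta(\bar S_i)\big)\chi_i,
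\qquad
A_j^+=\zeta'(\bar S_n-\bar S_{j-1+\Gamma})\prod_{j-1+\Gamma\le i<n}\chi_i,
\]
where $A_j^+=0$ if $j+\Gamma>n$. These are a past function at $j-1$ and a
future function at $j-1+\Gamma$. We have $\sum_jA_j^-\le1$. By \eqref{clt},
$\E A_j^+\le1/4$ for all $j$, provided that $u$ is small and $K$ is large.

Let $G$ be the event that all times in $[0,n+\Gamma]$ are tame, so that
$\Prob(G^c)=\OO(1/m)$. On $G$, if $A_j^->0$, then either $|\bar S_n|\ge b$
or $A_j^+=1$. By Proposition \ref{mixing}, the sum $\Pi=\sum_j\E A_j^-$
satisfies
\[
\Pi\le\Prob(G^c)+\Prob(|\bar S_n|\ge b)+(1/4+\eta)\Pi+o(1).
\]
Also, $\sum_jA_j^-=1$ on $G\cap\{\max_{j\le n}|\bar S_j|\ge5b\}$. Letting
$K\to\infty$ and then $m\to\infty$, we get
\[
\limsup_{K\to\infty}\Prob\Big(\max_{j\le n}|\bar S_j|\ge5b\Big)
\le2\,\Prob(|\sigma B_u|\ge b)=o(u)\qquad\text{as }u\to0.
\]
Cover $[0,T]$ by $\OO(1/u)$ intervals of length $u$ and use stationarity.
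This gives the usual modulus of continuity criterion for tightness
\cite[Section 7]{Bi}. \qed

\subsection{Proof of Theorem \ref{main}}

Take $K=\eps^{-\alpha}$, $\varphi=v$ and $N=\eps^{-2}=K^{2/\alpha}$. Since
$\alpha\ge1$, we have $N\le K^2$. With $x_j=\theta_j$, we have
$r_n-r_0=N^{-1/2}S_n$.

Suppose first that $\theta_0$ has a Lipschitz density $\varpi$, and that
$r_0$ is independent of it and uniform on an interval. Since
\[
x_1=x_0+Kv(x_0)+\eps^{-1-\alpha}r_0\pmod1,
\]
the law of $(x_0,x_1)$ is within $\OO(\eps^{1+\alpha})$ of
$\varpi(x_0)\,dx_0dx_1$ in total variation. So Theorem \ref{main2} applies.
Finite convex combinations of such initial laws are dense, in total
variation, among all absolutely continuous laws. The theorem follows. \qed

\appendix

\section{Measure of noncritical pieces of orbit}\label{app:measure}

\begin{lem}\label{count}
Let $J_0,J_k\subset\T$ be measurable, and let $4\le\lambda_j\le\Lambda_j$.
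Then
\begin{multline*}
\Prob\big(x_0\in J_0,\ x_k\in J_k,\ \lambda_j\le|a_j|\le\Lambda_j
\text{ for }0<j<k\big)\\
\le|J_0|\,|J_k|\prod_{0<j<k}
C\Big(\frac1{\lambda_j}+\min\Big(1,\frac{\Lambda_j}K\Big)\Big).
\end{multline*}
The constant $C$ does not depend on $R$.
\end{lem}

\begin{proof}
By (M1), the set $\{2^i\le|a|<2^{i+1}\}$ splits into at most $C(1+4^i/K)$
arcs, on each of which $g$ varies by at most $1$. Choose one such arc for
each $0<j<k$, and lift it to $[0,2]$. Lift $x_0$ and $x_k$ to $[0,1)$.

Each integer $x_{j-1}+x_{j+1}-g(x_j)$ then takes at most six values. Given
these integers and $x_0,x_k$, there is at most one orbit. Indeed, the
difference of two orbits solves $b_jw_j=w_{j-1}+w_{j+1}$ with $|b_j|>2$ and
$w_0=w_k=0$.

By \eqref{area} and (D2), the orbits passing through the chosen arcs have
measure at most $|J_0||J_k|\prod_jC2^{-i_j}$, where $i_j$ is the dyadic
index of the $j$-th arc. It remains to sum over the arcs. For each $j$, we
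sum $2^{-i}(1+4^i/K)$ over $\lambda_j/2\le2^i\le\min(\Lambda_j,CK)$.
\end{proof}

\begin{lem}\label{mostgood}
The probability that $[1,\ell]$ has no critical times and more than
$\ell/10$ times which are not good is at most $2e^{-\ell}K^{-2}$.
\end{lem}

\begin{proof}
Let $\lambda=e^\ell$. There are two cases. In each we fix the set of times
involved, in at most $2^\ell$ ways.

Suppose that at least $\ell/20$ times have $\lambda\le|a_j|<K^{3/4}$. Lemma
\ref{count} with $J_0=J_k=\T$ bounds the probability by
$C^\ell(2/\lambda)^{\ell/20}$. This is less than $K^{-3}$, because
$\ell^2\gg\log K$.

Otherwise, at least $\ell/20$ times have $R\le|a_j|<\lambda$. Apply Lemma
\ref{count} between the first and the last of them. By (M1), the
probability is at most $C^\ell(\lambda/K)^2(2/R)^{\ell/20-2}$. For large
$R$, this is at most $e^{-\ell}K^{-2}$.
\end{proof}

\begin{lem}\label{pairs}
Let $\mathcal P$ be the set of $z$ for which $0$ is critical and another
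critical time comes before the next good time. Then
$\Prob(\mathcal P)\le C_RK^{-2}$.
\end{lem}

\begin{proof}
Suppose that the next critical time is $k$. By Lemma \ref{count}, the
probability is at most $(CR/K)^2(C/R+CK^{-1/4})^{k-1}$. For large $R$, the
sum over $k\ge1$ is at most $2(CR/K)^2$.
\end{proof}

\section{Auxiliary lemmas}\label{app:aux}

\begin{lem}\label{cover}
Let $E\subset E^+\subset\T$ be measurable. Suppose that each point of $E$
lies in an open arc $J\subset E^+$ with $|E\cap J|\le\delta|J|$. Then
$|E|\le2\delta|E^+|$.
\end{lem}

\begin{proof}
Cover a compact subset of $E$ by a minimal finite family of such arcs. No
point lies in three of them, so their total length is at most $2|E^+|$.
Conclude by inner regularity.
\end{proof}

\begin{lem}\label{poly}
Let $P$ be a nonzero polynomial of degree at most $d$, and let
$M=\max|P|$ over the complex disc $|t|\le\tau$. For $0<\delta<1$,
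\[
\big|\{t\in[-\tau,\tau]:|P(t)|\le\delta M\}\big|\le C_d\,\delta^{1/d}\tau.
\]
\end{lem}

\begin{proof}
Rescale so that $\tau=1$, and let $0<h<1$. Suppose that $t\in[-1,1]$ is at
distance at least $h$ from every root. Then each linear factor of $P$ at
$t$ is at least $h/3$ times its maximum on the disc, so
$|P(t)|\ge(h/3)^dM$. Take $h=4\delta^{1/d}$. If this number is at least
$1$, the claim is trivial.
\end{proof}

\end{document}
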